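\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ev}{\mathcal E}
\newcommand{\HH}{\mathsf H}
\newcommand{\XX}{\mathsf X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title{Stable quadrangulations are transient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\alpha\in(1,2)$, we show that simple random walk on the infinite quadrangulation coded by a discrete $\alpha$-stable snake is almost surely transient, and that the resistance from a ball to infinity decays polynomially in the radius. The uniform infinite quadrangulation, which corresponds to $\alpha=2$, is recurrent. The proof rests on a bound for vertex extremal length which holds uniformly over all scales.
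\end{abstract}

\section{Introduction}

This paper concerns random walk on the planar maps coded by stable snakes. Archer, Carrance and M\'enard studied the Brownian snake on a stable tree in \cite{ACM1} as preparation for a theory of random planar geometry beyond the Brownian sphere. In \cite{ACM2} they introduced \emph{stable quadrangulations}, the images of heavy-tailed labelled trees under the Cori--Vauquelin--Schaeffer (CVS) bijection. They showed that the subsequential scaling limits have dimension $2\alpha/(\alpha-1)$, and conjectured that the limit is unique and is a sphere. These metric features parallel those of the Brownian case. We show that the potential theory is different in kind as soon as $\alpha<2$.

Fix $\alpha\in(1,2)$ and an offspring distribution $\mu$ of mean one such that
\begin{equation}\label{eq:mu}
c\,k^{-1-\alpha}\le \mu(k)\le C\,k^{-1-\alpha}\qquad\text{for all large }k.
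\end{equation}
Let $T_\infty$ be the $\mu$-Bienaym\'e--Galton--Watson (BGW) tree conditioned to survive. Give it labels $\ell$ which vanish at the root and have independent uniform increments in $\{-1,0,1\}$ along edges. The \textbf{infinite stable quadrangulation} $Q_\infty$ is obtained by joining each corner to its \emph{successor}, the next corner in contour order with a smaller label. It is the local limit of the corresponding finite quadrangulations of \cite{ACM2}, since conditioned trees converge to $T_\infty$ \cite{Jan} and the CVS mapping is continuous \cite{CMM}. Write $B_r$ for the ball of radius $r$ around its root.

\begin{theorem}\label{thm:main}
Simple random walk on $Q_\infty$ is almost surely transient. Moreover, there is $\eta>0$ such that, almost surely,
\[
R_{\mathrm{eff}}(B_r\leftrightarrow\infty)\le r^{-\eta}\qquad\text{for all large } r.
\]
\end{theorem}

To our knowledge the type of this walk was not known for any $\alpha\in(1,2)$. Local limits of finite planar graphs are recurrent when degrees are bounded \cite{BS}, or have exponential tails \cite{GGN}; this covers the uniform infinite quadrangulation. Heavy tails alone do not force transience, as the tree $T_\infty$ shows. Budd and Curien \cite{BC} proved transience for another model with large degrees, in a phase where balls grow exponentially. Curien, Hutchcroft and Nachmias \cite{CHN} studied resistances in causal maps built on stable trees, and left their type open. Results on resistances and conformal embeddings such as \cite{GM,HY} rely on a link with Liouville quantum gravity, and no such link is known for stable quadrangulations.

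The proof goes through two estimates of independent interest. Put
\[
\beta=\frac2{\alpha-1}>2,\qquad a=1+\frac1\beta=\frac{\alpha+1}2,\qquad d=\alpha\beta=\beta+2 .
\]
Consider the part of the map which lies between two geodesics, has a top boundary of length $n$, and spans $t$ label levels. Its natural shape is $n\asymp t^\beta$. Let $V(n,t)$ be the vertex modulus, or inverse extremal length, of the paths crossing it from top to bottom. Let $V^*(n,t)$ be the modulus of the crossings which use only faces, so that the vertices act as obstacles. Precise definitions are in Section~\ref{sec:pre}.

\begin{theorem}\label{thm:V}
There is $C<\infty$ such that $\E V(n,t)\le C\,n\,t^{-\beta}$ for all $n,t\ge1$.
\end{theorem}

\begin{theorem}\label{thm:Vstar}
There is $\eta>0$ such that $\Pb(V^*(n,t)>t^{-\eta})\le t^{-\eta}$ for all large $t$ and all $n\le t^{\beta+\eta}$.
\end{theorem}

Theorem~\ref{thm:V} is an estimate of Russo--Seymour--Welsh type, in a model with no symmetry exchanging the directions along and across level sets. We use the vertices of large degree, or \emph{hubs}, instead. In a planar graph a very large current cannot steer around obstacles, and a hub stops it. Theorem~\ref{thm:V} then implies that a circle packing of the map has large discs near every face at many scales. The faces therefore occupy a small area, as in a Sierpi\'nski carpet, and this gives Theorem~\ref{thm:Vstar}.

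Vertex extremal length is due to Cannon \cite{Can}, and its use with circle packings to He and Schramm \cite{HS}. Our slicing by labels is a version of Krikun's skeleton decomposition \cite{Kri}. The area bound is a mean porosity argument in the spirit of \cite{KR}. We do not determine the resistance exponent. We also use the pointwise form of \eqref{eq:mu}, in Section~\ref{sec:hubs}, whereas \cite{ACM2} assumes an asymptotic equivalent for the tail of $\mu$.

Constants $c,C$ depend only on $\mu$ unless stated otherwise, and we omit integer parts.

\section{Prerequisites on labelled trees and moduli}\label{sec:pre}

\subsection{Two planar graphs}

Let $T$ be a finite labelled plane tree, or $T_\infty$. A \textbf{step} is the passage from a corner to the next one in contour order, that is, one side of an edge. Define a graph $\HH$ on the steps by joining
\begin{enumerate}[(i)]
\item consecutive steps;
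\item the two sides of each edge;
\item each step from label $j-1$ to label $j$ with the next step from $j$ to $j-1$.
\end{enumerate}
Draw the contour as a circle (a line for $T_\infty$), with edges (ii) on one side and edges (iii) on the other. Then $\HH$ is a plane graph with degrees at most $4$. The faces on the first side are the vertices of $T$. We call the faces on the second side \textbf{links}: a link is a class of corners with the same successor. The graph $\HH$ plays the role of the dual of the quadrangulation; see Section~\ref{sec:trans}.

Let $\XX$ be obtained from $\HH$ by adding a node in each face, joined to the steps around that face. Its \textbf{nodes} are thus steps, vertices and links.

The \textbf{descent} from a corner is the following path in $\XX$. It starts at the link of the corner, and then visits alternately the next step reaching a new minimal label and the link at the end of that step. In a finite tree it ends at the link $\omega$ of minimal label.

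\subsection{Islands and strips}

A \textbf{$j$-island} is a connected component of $\{\ell\ge j\}$ in the tree. The steps along its boundary edges form a cycle of $\HH$, its \textbf{shore}. The shore separates the \emph{inside} of the island (its vertices, steps and links) from the rest of $\XX$. When an island is entered through one boundary edge, the others are its \textbf{exit edges}.

A \textbf{planted tree} is an edge with a uniform label increment, followed by a labelled BGW tree. A \textbf{falling tree} is the same with first increment $-1$. Attach $n$ independent falling trees to a root labelled $0$. \textbf{Line $j$} is the shore of the $(-j)$-island containing the root, and $Z_j$ is its number of tree edges. These edges carry independent falling trees.

The island entered through an edge of line $j$ is a \textbf{slot}, and its exit edges belong to line $j+1$. Heights in a slot are measured from its lowest label. Let $N$ be the number of exit edges of a slot, and put $z(k)=\Pb(N=k)$. Then $(Z_j)$ is a branching process with offspring law $z$, started from $n$.

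The \textbf{strip} of depth $t$ is the graph $\XX$ of this forest, without the root and without the nodes beyond line $t$. Here the contour is not closed up into a cycle; if it is, we speak of a \emph{cyclic strip}. The \textbf{left side} consists of the first step and the descent from the first corner. The right side is defined by symmetry. We use the same words for forests of planted trees.

An interval of consecutive trees defines a substrip. It communicates with the trees on its left only through its left side, and likewise on the right. This gives:
\begin{itemize}
\item[(S)] If an interval of trees reaches the last line of a strip, then every path from the trees on its left to those on its right \textbf{traverses} it, meaning that it has a subpath in the substrip joining the two sides. In a cyclic strip, two such intervals separate in the same way.
\end{itemize}

\subsection{Branching estimates}

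Stop a labelled BGW tree with root label $i\ge0$ wherever the label first becomes negative. By the Green function of the label walk,
\begin{equation}\label{eq:green}
\E\,\#\{\text{vertices with label }j\}\le C(1+i\wedge j),\qquad j\ge0 .
\end{equation}

\begin{lemma}\label{lem:br}
Let $\Pb_n$ refer to $Z_0=n$, and let $u_j=\Pb_1(Z_j>0)$. For $j,y\ge1$:
\begin{enumerate}[(a)]
\item $\E N=1$, $\ \Pb(N>y)\asymp y^{-a}$, $\ u_j\asymp j^{-\beta}$ and $u_j-u_{j+1}\asymp j^{-\beta-1}$.
\item $\Pb_n(\max_{i\le j}|Z_i-n|\ge y)\le Cnjy^{-a}$. The same holds for the $\mu$-branching process, with $\alpha$ in place of $a$.
\item $\Pb_1(cj^\beta\le Z_j\le Cj^\beta)\ge cj^{-\beta}$.
\item A sum of more than $\beta$ independent variables with law $\Pb_1(Z_j\in\cdot\mid Z_j>0)$ has no atom larger than $Cj^{-\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Recurrence of the label walk gives $\E N=1$. Let $f$ be the generating function of $\mu$, so that $\psi(y):=f(1-y)-1+y\asymp y^\alpha$. Let $g_j$ be the generating function of $Z_j$ under $\Pb_1$. For $s\in[0,1)$, the numbers $y_j=1-g_j(s)$ decrease to $0$ and satisfy $y_{j+1}\ge cy_j$. Decomposing a tree at its root gives
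\[
y_{j-1}-2y_j+y_{j+1}=3\psi\Big(\frac{y_{j-1}+y_j+y_{j+1}}3\Big),\qquad j\ge1 .
\]
This is the discrete form of the equation $\frac12v''=v^\alpha$ of \cite{ACM1}, and we use the same first integral. Multiplying by $y_{j-1}-y_{j+1}$ and summing yields $(y_0-y_1)^2\asymp y_0^{\alpha+1}$, that is, $g_1(s)-s\asymp(1-s)^a$. The tail bound follows by the usual Tauberian argument. The other bounds follow from $u_j-u_{j+1}\asymp u_j^a$.

(b) The expected number of individuals before generation $j$ is $nj$. Apply a union bound to offspring numbers above $y$, Markov's inequality to the drift caused by truncating at $y$, and Doob's $L^2$ inequality to the remaining martingale. Each contributes at most $Cnjy^{-a}$.

(c) By (a) and (b), the events $\{Z_j<cj^\beta\}$ and $\{Z_j>Cj^\beta\}$ contribute at most $1/2$ to $\E_1Z_j=1$.

(d) Let $0<|\theta|\le\pi$. For a suitable integer $s\asymp|\theta|^{-1/\beta}$, part (c) and the atom at $0$ give $|g_s(e^{i\theta})|\le1-cs^{-\beta}\le g_{Cs}(0)$. (When $\theta$ is not small, take $s=1$ and use $z(0),z(1)>0$.) For $j\ge2s$ it follows that
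\[
|g_j(e^{i\theta})-g_j(0)|\le2(u_{j-s}-u_{j+Cs})\le Csj^{-\beta-1}.
\]
So the conditional characteristic function is at most $1\wedge C|\theta|^{-1/\beta}/j$ in modulus. Conclude by Fourier inversion.
\end{proof}

The probability of a labelled tree is a product of factors $\mu(\deg-1)$ for vertices and $1/3$ for edges, so it is easy to change the root. Let $I$ be an island at height $t\ge1$ in a slot. Seen from $I$, the rest of the slot consists of falling trees cut at depth $t$. There is a tree $\tau$ containing the entrance of the slot, and a forest $F$ on the exit edges of $I$. Comparing the products gives, for $\Phi\ge0$,
\begin{equation}\label{eq:reroot}
\E\sum_{I\text{ at height }t}\Phi(I,\tau,F)=\E\big[Z_t(\tau')\,\Phi(I',\tau',F')\big].
\end{equation}
Here $I'$ is a slot, and $\tau'$ and the $N(I')$ trees of $F'$ are independent falling trees cut at depth $t$.

Call a forest $F$ of $k$ trees \textbf{regular} if $|Z_t(F)-k|\le k/4$. In a slot with $p$ exit edges, the \textbf{principal island} at height $t$ is the first island at that height, in contour order, with between $p/2$ and $2p$ exit edges. It need not exist. Set
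\[
\bar z(k)=z(k)\wedge k^{-1-a}.
\]

\begin{lemma}\label{lem:principal}
There are constants $\delta_0,C_1$ with the following properties.
\begin{enumerate}[(a)]
\item Let $1\le t\le\delta_0k^{1/\beta}$, and let $\mathcal A$ be a set of regular forests of $k$ trees. The principal island at height $t$ exists and has its forest in $\mathcal A$ with probability at least $\frac12z(k)\Pb_k(\mathcal A)$.
\item $\sum_{y\le k\le C_1y}\bar z(k)\ge cy^{-a}$ for all large $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An island with $k$ exit edges and a regular forest is principal provided that $Z_t(\tau)\le k/4$ and that $\tau$ contains no island at the same height with at least $k/4$ exit edges. Use Lemma~\ref{lem:br}(b) and \eqref{eq:green}. If $Dt^\beta\le k/4$, these conditions fail with $Z_t(\tau')$-biased probability at most
\[
CD^{1-a}+Dt^\beta\cdot Ctk^{-a}.
\]
This is below $1/2$ for $D$ large and then $\delta_0$ small. Now apply \eqref{eq:reroot}.

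(b) Take $t=\delta y^{1/\beta}$ with $\delta$ a small constant. Consider the event that the principal island at height $t$ has $k\in[2y,Cy]$ exit edges, and has a regular forest in which more than $\beta$ trees reach depth $t$. By (a), this event has probability at least $cy^{-a}$. It forces $N\in[y,C_1y]$. By \eqref{eq:reroot} and Lemma~\ref{lem:br}(d), its intersection with $\{N=p\}$ has probability at most $z(p)\wedge Cy^{-1-a}\le C\bar z(p)$. Sum over $p$.
\end{proof}

\subsection{Moduli and currents}

A \textbf{metric} is a function $\rho\ge0$ on nodes. Its energy is $\|\rho\|^2=\sum_v\rho(v)^2$, and the length of a path is $\rho(\gamma)=\sum_{v\in\gamma}\rho(v)$. The \textbf{modulus} $\Mod\Gamma$ of a path family is the least energy of an \emph{admissible} metric, one which gives length at least $1$ to every path of $\Gamma$. It is monotone and subadditive in $\Gamma$.

Let $V(n,t)$ be the modulus of the paths joining lines $0$ and $t$ in the strip of $n$ falling trees. Let $V^*(n,t)$ be the modulus of those which use only steps.

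A \textbf{current} is a finite measure $\nu$ on simple paths whose flux $\theta(v)=\nu(\gamma\ni v)$ satisfies $\theta(\gamma)\le1$ for $\nu$-almost every $\gamma$. Then $\|\theta\|^2\le|\nu|$, and so, for every metric $\rho$,
\begin{equation}\label{eq:CS}
\int\rho(\gamma)\,\nu(d\gamma)\le\|\rho\|\,|\nu|^{1/2}.
\end{equation}
In a finite graph, $\Mod\Gamma$ is the largest mass of a current on $\Gamma$. One inequality is \eqref{eq:CS}; for the other, take the Lagrange multipliers of the optimal metric. Restricting a current, or replacing its paths by subpaths, gives a current.

The next lemma says that large currents towards different obstacles add up.

\begin{lemma}\label{lem:add}
Let $S,U_1,\dots,U_n$ be disjoint connected sets of nodes in a finite plane graph. Let $\Gamma_i$ be a family of paths which avoid all these sets and join a neighbour of $S$ to a neighbour of $U_i$. Then
\[
\sum_i\Mod\Gamma_i\le2\Mod\Big(\bigcup_i\Gamma_i\Big)+C_n,
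\]
where $C_n$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $q=20n$ and $m_0=4(nq+1)^2$. At a cost of $nm_0$, we may discard the indices with $\Mod\Gamma_i<m_0$. Let $\nu_i$ be a maximal current on $\Gamma_i$, with flux $\theta_i$. Independent samples from $\nu_i/|\nu_i|$ and $\nu_j/|\nu_j|$ intersect with probability at most $\langle\theta_i,\theta_j\rangle/(|\nu_i||\nu_j|)\le1/m_0$. This includes the case $i=j$.

Sample $q$ paths for each index, and one further path $\gamma$ for a given index $i$. With probability at least $3/4$ they are all disjoint. Contracting $S$ and each $U_j$ then turns them into the edges of a connected plane multigraph, in which every edge joins $S$ to some $U_j$. Its faces have even degrees, and $\sum(\deg-2)\le2n$ by Euler's formula. So at most $4n$ edges border a face which is not a digon.

By exchangeability, with probability at least $3/4-4n/q\ge1/2$ the paths are disjoint and $\gamma$ borders only digons. In that case $\gamma$ lies inside a digon between $S$ and $U_i$ in the multigraph formed without it.

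Hence, for some disjoint realisation of the $q$ paths per index, the restrictions of the $\nu_i$ to paths lying inside such digons have total mass at least $\frac12\sum_i|\nu_i|$. These restrictions use disjoint sets of nodes, so their sum is a current.
\end{proof}

\section{Moduli of strips}\label{sec:strips}

We prove Theorem~\ref{thm:V} first for strips with artificial obstacles, and then compare these obstacles with hubs.

Fix $\delta\in(0,\delta_0]$ and $k_0\in[1,\infty]$. Independently in each slot with $p\ge k_0$ exit edges, choose $t$ uniformly in $\{1,\dots,\lceil\delta p^{1/\beta}\rceil\}$. If the principal island at height $t$ exists and has $k$ exit edges, declare it a \textbf{hole} with probability $\bar z(k)/z(k)$. As a set of nodes, a hole consists of the vertices and steps inside the island. A superscript $\circ$ indicates that only paths avoiding holes are counted. When $k_0=\infty$ there are no holes and we drop the superscript. Set
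\[
v^\circ(t)=\sup_n\frac{t^\beta}n\,\E V^\circ(n,t)\le 2t^\beta .
\]

A \textbf{block} for depth $t$ is a forest of $A_0t^\beta$ falling trees, or of $A_0t^\beta$ planted trees. By Lemma~\ref{lem:br}(b) and the law of large numbers, we may fix $A_0\ge1$ so that, with probability at least $0.9$, every line down to depth $2t$ has between $A_0t^\beta/2$ and $2A_0t^\beta$ edges.

Let $w^\circ(t)$ be the least number such that, for both kinds of block, the following has probability at least $1/2$: the block reaches line $t$, and the paths traversing its strip of depth $t$ while avoiding holes have modulus at most $w^\circ(t)$. Such a block is a \textbf{barrier}. We have $v^\circ\le v$ and $w^\circ\le w<\infty$.

A node belongs to at most two disjoint intervals of trees which reach the last line. Averaging metrics therefore shows that a strip containing $q$ barriers has traversal modulus at most $2w^\circ(t)/q$. Adding currents shows that $\E V^\circ(qn,t)\ge\frac q2\E V^\circ(n,t)$.

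\subsection{General inequalities}

\begin{lemma}\label{lem:gen}
The following hold, with constants independent of $\delta$ and $k_0$.
\begin{enumerate}[(a)]
\item For $H\ge2$, $n\ge H^\beta$ and any event $\Ev$, $\ \E[V^\circ(n,H);\Ev]\le CnH^{-\beta}v^\circ(H/2)\,\Pb(\Ev)^c$.
\item For $H\ge 2$ and large $A$, $\ v^\circ(H)\le\frac CA\big(\E V^\circ(AH^\beta,H)+v^\circ(H/2)+w^\circ(H)\big)$.
\item There is $\delta_1\in(0,1/4)$ such that $w^\circ(H)\le\frac14w^\circ(2\delta_1H)+Cv^\circ(\delta_1H)$ for $H\ge1/\delta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The modulus is at most that of the upper half, and at most that of the lower half. Put $g=v^\circ(H/2)(H/2)^{-\beta}$. The first of these moduli has mean at most $ng$. Given the upper half, the second has mean at most $Z_{H/2}\,g$. For $b\in(1/a,1)$ and large $y$, Lemma~\ref{lem:br}(b) gives
\[
\Pb(V^\circ(n,H)>yng)\le y^{-1}y^{b-1}+\Pb(Z_{H/2}>y^bn)\le y^{b-2}+Cy^{-ab}.
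\]
Both exponents are below $-1$, so H\"older's inequality applies.

(b) By the remark before the lemma, it suffices to consider very long strips. Divide one into groups of $AH^\beta/2$ trees. Call a group good if a quarter of its blocks are barriers; this fails with probability at most $e^{-cA}$. By (S), a crossing either traverses a good group, or stays within two successive good groups and the $i\ge0$ bad ones between them. By (a), the expected modulus per group is therefore at most
\[
Cw^\circ(H)/A+\E V^\circ(AH^\beta,H)+C\sum_{i\ge1}iAe^{-cAi}\,v^\circ(H/2).
\]

(c) Take a block for depth $H$ and put $h=\delta_1H$. A traversing path either crosses from line $ih$ to line $(i+1)h$ for some $i$, or stays in a band between lines $ih$ and $(i+2)h$. For planted trees, the first band includes everything above line $0$. If $\delta_1$ is small then, with probability at least $0.8$, each of the $O(1/\delta_1)$ bands contains $c\delta_1^{-\beta}$ barriers for depth $2h$. Applying Markov's inequality to the crossings, we get
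\[
w^\circ(H)\le C\delta_1^{\beta-1}w^\circ(2h)+C\delta_1^{-\beta-1}v^\circ(h).\qedhere
\]
\end{proof}

\subsection{Strips with holes}

Write $M(H)=\max_{s\le H}\max(v(s),w(s))$.

\begin{proposition}\label{prop:holes}
There are $\delta,c,C>0$ such that, for all $H\ge1$ and all finite $k_0$,
\[
v^\circ(H)\le C\big(k_0^{1/\beta}/H\big)^cM(H)+C.
\]
\end{proposition}

\begin{proof}
Fix a small $\eta>0$. We use parameters
\[
n=AH^\beta,\qquad W\ge 2n,\qquad k_*=(\eps H)^\beta,\qquad h\le H/100,\qquad\delta .
\]
The numbers $A$, $W/H^\beta$, $1/\eps$, $H/h$ and $1/\delta$ are large constants, chosen in that order. We assume that $H/k_0^{1/\beta}$ is large compared with all of them. Throughout,
\[
k\in[k_*,C_1k_*]\qquad\text{and}\qquad1\le t\le\delta(k/2)^{1/\beta},
\]
so that $t\le h$ and $2k_0\le k\le n$. Let $M^\circ$ be the maximum of $v^\circ$ and $w^\circ$ over $[h,H]$. Let $V=V^\circ(n,H)$, and let $\nu$ be a maximal current, with paths run from line $H$ up to line $0$.

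\textbf{Step 1: most paths climb $t$ lines without moving far.} For $i\le H/2$ a multiple of $h$, divide the trees of line $i$ into blocks for depth $3h$. Call $i$ \emph{good} if, on each line from $i$ to $i+2h$, any $k_*/4$ consecutive edges include all the descendants on that line of some barrier.

Let $y=C\log(H/h)$. The index $i$ is good unless there are $y$ consecutive non-barriers, or some block has more than $k_*/(20y)$ descendants on one of these lines. On $\{Z_i\le W\}$, this has probability at most
\[
CWh^{-\beta}2^{-y}+CWh(k_*/y)^{-a},
\]
which tends to $0$ with $h/H$. Let $\Ev$ be the event that $\max_{j\le H}Z_j\le W$ and that at least half of the indices $i$ are good. By Lemma~\ref{lem:gen}(a), we can ensure that $\E[V;\Ev^c]\le\eta AM^\circ$.

Let $i$ be good and $j\in[i+h,i+2h)$. Consider the portion of a path between its first visits to lines $j$ and $j-t$. Call the path \emph{slow} at $j$ if this portion traverses a barrier of line $i$, or crosses from line $i+2h$ to line $i+3h$. Call it \emph{quick} at $j$ otherwise.

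Let $\rho$ be the sum of the optimal metrics for all these traversals and crossings. They have bounded overlap, so $\E\|\rho\|^2\le CA(H/h)^{1+\beta}M^\circ$. Portions whose indices $j$ are congruent modulo $t$ share only endpoints. Hence a path $\gamma$ is slow at no more than $2t\rho(\gamma)$ values of $j$. By \eqref{eq:CS}, for small $\delta$,
\begin{equation}\label{eq:quick}
\begin{split}
\sum_j\E[\nu(\text{quick at }j);\Ev]&\ge\frac H4(\E V-\eta AM^\circ)-CtA(H/h)^{(1+\beta)/2}M^\circ\\
&\ge\frac H4(\E V-2\eta AM^\circ).
\end{split}
\end{equation}

\textbf{Step 2: current into a shallow forest.} Let $j\le3H/5$, and let $F$ be a strip of $k$ falling trees of depth $t$, without holes. Below it put a strip of depth $H-j$ with holes, built on the edges of the last line of $F$ and on $W$ further edges on each side. Consider the paths in the union which join the bottom line to the top line of $F$ and avoid holes. Let $\varphi(k,t,j)$ be the expectation of their modulus, restricted to the event that $F$ is regular.

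Take a path which is quick at $j$, and stop it at line $j-t$. By (S) and the goodness of $i$, its part above line $j$ lies in $k_*/2$ consecutive trees of line $j-t$. Extend that line by $k$ independent trees on each side. Then the stopped path is accommodated by at least $k/2$ of the at most $Z_{j-t}+k$ intervals of $k$ trees which meet the original line. The stopped paths form a current, and $\E Z_{j-t}=n$. So, without the regularity restriction, we would have
\[
(n+k)\,\varphi(k,t,j)\ge\tfrac k2\,\E[\nu(\text{quick at }j);\Ev].
\]
Since every path crosses the lower strip, irregular forests contribute to the expected modulus at most
\[
CM^\circ H^{-\beta}\,\E[2W+Z_t(F);\,F\text{ irregular}]\le C\delta\,WH^{-\beta}M^\circ .
\]
For small $\delta$, \eqref{eq:quick} thus gives
\begin{equation}\label{eq:phi}
\sum_{1\le j\le3H/5}\varphi(k,t,j)\ge\frac{k_*H}{16n}\,(\E V-3\eta AM^\circ).
\end{equation}

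\textbf{Step 3: adding the currents into holes.} Take a new strip of depth $H$ with $6W$ trees. List the holes which have $k\in[k_*,C_1k_*]$ exit edges, lie above line $3H/5$, and descend from the middle $2W$ trees. Order them by line, and then from left to right. Their expected number is at most $CWHk_*^{-a}$, which is bounded in $H$. Let the \emph{targets} $U_i$ be the first $n_0$ of them, for a large constant $n_0$.

Let $S$ be line $H$. Let $\Gamma_i$ consist of the paths which avoid $S$ and all holes, and join a neighbour of $S$ to the shore of $U_i$. Each of them crosses from line $H-1$ to line $3H/5$. By Lemma~\ref{lem:add},
\begin{equation}\label{eq:upper}
\E\sum_i\Mod\Gamma_i\le CWH^{-\beta}M^\circ+C_{n_0}.
\end{equation}

For a lower bound, consider the middle slots whose exit edges lie on line $j$. Their expected number is $2W$. By the uniform integrability in Lemma~\ref{lem:br}(b), if $n_0$ is large then on average at least $W$ of them are preceded by fewer than $n_0$ targets. Independently, with probability at least $1/2$, each outer third has at least $W$ edges on line $j$.

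Given all this, the slot itself and the trees beyond line $j$ have their original laws. A slot contains at most one hole, so the forest of a hole contains no other. Lemma~\ref{lem:principal} and \eqref{eq:phi} now give
\[
\E\sum_i\Mod\Gamma_i\ge cW\sum_{k}\frac{\bar z(k)}{\delta k^{1/\beta}}\sum_{t,j}\varphi(k,t,j)\ge\frac{cW}{\eps n}\,(\E V-3\eta AM^\circ),
\]
where we used $k_*^{1-a}H=1/\eps$. The constant $c$ here, and the constant $C$ in \eqref{eq:upper}, do not depend on our parameters. Hence $\E V\le(3\eta+C\eps)AM^\circ+C'$. By Lemma~\ref{lem:gen}(b),
\[
v^\circ(H)\le C(\eta+\eps+1/A)\,M^\circ+C''.
\]

\textbf{Step 4: iteration.} Put $Y=\max(v^\circ,w^\circ/C_2)$, where $C_2\ge1$ is at least four times the constant in Lemma~\ref{lem:gen}(c). With the parameters suitably fixed, we have shown that
\[
Y(H)\le\tfrac12\max_{cH\le s\le H}Y(s)+C\qquad\text{for all }H\ge Ck_0^{1/\beta}.
\]
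Let $Y_i$ be the maximum of $Y$ over $[Cc^{-i}k_0^{1/\beta},H]$. Then $Y_0\le M(H)$, and $Y_{i+1}\le Y_i/2+C$ as long as the interval is nonempty. This proves the proposition.
\end{proof}

\subsection{From holes to hubs}\label{sec:hubs}

The next statement contains Theorem~\ref{thm:V}.

\begin{proposition}\label{prop:bounded}
The functions $v$ and $w$ are bounded.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gen}(c), as in Step 4, it suffices to show that for each $\eta>0$ we have $v(H)\le\eta M(H)+C_\eta$ for all large $H$. Fix $\delta$ as in Proposition~\ref{prop:holes}, and write $M=M(H)$. We choose large constants $A$, $W/H^\beta$, $q$, $1/\eps$, $n_0$, in that order. Put $n=AH^\beta$ and $k_0=(\eps H)^\beta$.

Call a vertex in the upper half of the strip \emph{heavy} if it has at least $k_0/4$ children and its height in its slot is at most $2W^{1/\beta}$. By \eqref{eq:green}, the expected number of heavy vertices is bounded in $H$. Let $\Ev$ be the event that there are at most $n_0$ of them and that $\max_{j\le H}Z_j\le W$. By Lemma~\ref{lem:gen}(a), we may assume $\E[V(n,H);\Ev^c]\le\eta AM$.

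For an island $I$ in the upper half, let $\capa(I)$ be the modulus of the paths from line $H$ to its shore. It does not depend on the inside of $I$. Divide the upper half into $q$ bands of equal depth. A crossing either meets at least $q$ holes in the upper half, or crosses one of the bands while avoiding holes. Applying this to a maximal current gives
\begin{equation}\label{eq:split}
\E[V(n,H);\Ev]\le Cq^{1+\beta}A\,v^\circ\Big(\frac H{2q}\Big)+\frac1q\,\E\Big[\sum_{\text{holes }I}\capa(I);\Ev\Big].
\end{equation}

Write the last expectation as a sum over the configuration outside $I$. Suppose that $I$ has $k$ exit edges; on $\Ev$ we have $k_0/2\le k\le2W$. Summing over its inside, and including the probability that it is declared a hole, produces a factor of at most
\begin{equation}\label{eq:holeweight}
\frac{C\,\bar z(k)}{\delta k^{1/\beta}}\le\frac C\delta\,k^{-1-\alpha}.
\end{equation}

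We compare this with other ways of filling in $I$. Fix any one of its boundary edges $e$. We claim that the fillings in which $e$ is incident to a heavy vertex, and in which no other vertex is heavy, have total probability at least $ck^{-1-\alpha}$.

The probability of a filling does not depend on which boundary edge is the entrance, so let it be $e$. Let $S_i$ be the number of exit edges produced by the first $i$ children of the vertex at $e$. This is an aperiodic renewal process of mean one. By the renewal theorem and the law of large numbers, $\sum_{k/2\le i\le2k}\Pb(S_i=k)\to1$. By \eqref{eq:mu},
\[
\sum_{k/2\le i\le2k}\mu(i)\,\Pb(S_i=k)\ge ck^{-1-\alpha}.
\]
A given child produces another heavy vertex with probability at most $CW^{1/\beta}k_0^{-\alpha}$. Since the renewal mass function is bounded, excluding this costs at most $Ck^{-1-\alpha}\cdot kW^{1/\beta}k_0^{-\alpha}=O(k^{-1-\alpha}/H)$. This proves the claim.

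Now split a maximal current for $\capa(I)$ according to the boundary edge at which its paths end, and apply the claim to each edge. The new configuration has at most $n_0+1$ heavy vertices. The island $I$ is recovered from the new heavy vertex $u$ as the $\ell(u)$-island containing it. Let $\Gamma_u$ be the family of paths from line $H$ to a neighbour of $u$. With \eqref{eq:holeweight}, we obtain
\[
\E\Big[\sum_{\text{holes }I}\capa(I);\Ev\Big]\le\frac C\delta\,\E\Big[\sum_{u\text{ heavy}}\Mod\Gamma_u;\ \text{at most }n_0+1\text{ heavy vertices}\Big].
\]
The paths through a given node have modulus at most $1$. We may therefore discard the paths through heavy vertices, and apply Lemma~\ref{lem:add} with these vertices as targets. The right side is then at most $CAM/\delta+C'$.

By \eqref{eq:split}, Proposition~\ref{prop:holes} and Lemma~\ref{lem:gen}(b),
\[
v(H)\le C\Big(\frac1A+\eta+\frac1{\delta q}+q^{1+\beta}(q\eps)^c\Big)M+C''.
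\]
The coefficient of $M$ can be made arbitrarily small.
\end{proof}

From now on there are no holes.

\begin{corollary}\label{cor:cyclic}
Let $y\ge1$. A cyclic strip of $n$ falling trees and depth $t$ has crossing modulus at most $Cynt^{-\beta}$, with probability at least $1-1/y-Ce^{-cnt^{-\beta}}$.
\end{corollary}

\begin{proof}
Except with probability $Ce^{-cnt^{-\beta}}$, each quarter of the forest contains a barrier. A crossing which traverses none of these four barriers stays in two consecutive quarters. Apply Markov's inequality to the four resulting strips.
\end{proof}

\section{Hubs around every step}\label{sec:every}

Let $T$ consist of two independent BGW trees joined by an oriented root edge, with labels as before. Let $x$ be the root step. For any step $s$, write $\ell(s)$ for the label at its end. The probability of a given tree is $3^{-|T|}\prod\mu(\deg-1)$, where $|T|$ counts edges. In particular it does not depend on the choice of root step.

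We show that, at many scales, $x$ is surrounded by a ring of bounded modulus which is attached to a hub. The probability of failure is small enough for a union bound over all steps.

\begin{proposition}\label{prop:rings}
There are constants $R,K,c,C$ such that the following holds, with $r_k=R^k$. Let $J\ge1$. Outside an event of probability at most $Cr_J^{-(2d-1)}$, if $T$ has a label below $\ell(x)-r_J$, then at least $cJ$ indices $k\le J$ are \textbf{successful}. This means that there are a metric $\rho_k$ of energy at most $K$, sets of nodes $A_k$ and $B_k\subset O_k$, a vertex $u_k$, and at most one other vertex $o_k$, such that:
\begin{enumerate}[(i)]
\item $A_k$ and $B_k$ are connected, avoid $o_k$, and are adjacent to $u_k$. Moreover $x\in A_k$, $\omega\in B_k$, $\rho_k(u_k)\ge1$ and $\rho_k(\omega)=0$.
\item Every path from $A_k$ to $O_k$ has $\rho_k$-length at least $1$.
\item $O_k$ contains the steps and links whose labels are below $\ell(x)-r_k$. It also contains each step which, for every $j\le k$, lies inside an $(\ell(x)+r_j)$-island with at least $5Rr_k^\beta$ boundary edges.
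\item The sets $\operatorname{supp}\rho_k\setminus\{o_k\}$ are disjoint for distinct successful $k$.
\end{enumerate}
\end{proposition}

We take $\ell(x)=0$, so that line $j$ is the shore of the $(-j)$-island containing $x$. Let $R$ be a large integer, and put $m_k=Rr_k^\beta$. In the next subsection, constants do not depend on $R$.

\subsection{An exploration}

We reveal $T$ outwards from the root edge, in stages. At stage $k$ write $r=r_k$ and $m=m_k$. To \textbf{follow} an edge, look at the label of its far end and proceed as follows.
\begin{itemize}
\item If the label is $-r-1$, stop. The edge is a \textbf{floor edge}, and line $r$ is the \emph{floor}.
\item If the label is $r$, the edge enters an $r$-island. If this island has at most $4m$ exit edges, reveal it and follow them all. Otherwise call it a \textbf{knot}, reveal nothing inside it, and follow its first $2m$ and last $2m$ exit edges.
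\item In the other cases, consider the vertex at the far end. If it has at most $4m$ children, follow the edges to all of them. Otherwise call it a \textbf{knot}, and follow the first $2m$ and last $2m$.
\end{itemize}
Stage $1$ follows the root edge in both directions. Stage $k\ge2$ follows again, with the new parameters, the floor edges of stage $k-1$ and the edges leading to its knots. At a vertex-knot, children which are already recorded are skipped.

Island-knots need a convention. When a later stage reaches an exit edge of an island-knot of stage $j$, it may not be known whether this edge is among the first or last $2m_j$, whose trees are already recorded. If it is, we continue into an independent \textbf{dummy} falling tree. Dummy trees are explored like all others, and the record does not say which trees are dummies. Let $\F_k$ be generated by the record after stage $k$.

It is convenient to use a simpler law $\Qb$ on records. Under $\Qb$, everything is sampled afresh and independently, with two exceptions. A reopened vertex-knot is conditioned to have more than $4m_{k-1}$ children. A reopened island-knot is a slot conditioned on the event $E_k$ that its exploration at stage $k$ finds a knot or reaches more than $4m_{k-1}$ exit edges.

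Let $F_k$ and $G_k$ be the numbers of floor edges and knots after stage $k$. For small constants $\theta,\kappa>0$, set $X_0=1$ and
\[
X_k=\theta\,(F_k/m_k+\kappa G_k).
\]

\begin{lemma}\label{lem:lyap}
For large $R$,
\[
\E_\Qb[e^{X_k}\mid\F_{k-1}]\le\exp(CR^{-\beta}X_{k-1}),\qquad\text{and}\qquad\Pb\le\exp\Big(CR^{-\beta}\sum_{j<k}X_j\Big)\,\Qb\ \text{ on }\F_k .
\]
\end{lemma}

\begin{proof}
Write $m'=m_{k-1}$. By \eqref{eq:green}, the exploration of an unconditioned slot finds a knot with probability at most $C(m^{-a}+rm^{-\alpha})\le Cm^{-a}$. Hence
\begin{equation}\label{eq:ratio}
1\le\Pb(E_k)/\Pb(N>4m')\le1+CR^{-\beta}.
\end{equation}

To bound the $\Pb$-probability of a record, sum the product weights of $T$ and of the dummies over everything unexplored. In this sum, drop the requirement that former island-knots really have more than $4m_j$ exit edges. What remains is the product of the recorded weights and of the tail probabilities of the current knots. This equals the $\Qb$-probability, multiplied by one factor \eqref{eq:ratio} for each former island-knot. The second inequality follows.

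For the first, let $Y$ have law $\mu$ or $z$, with tail exponent $\gamma\in\{\alpha,a\}$. Since $\E Y=1$ and $\E(Y-4m)_+\ge cm^{1-\gamma}$,
\[
\E\exp\Big(\frac\theta m(Y\wedge4m-1)+\theta\kappa\mathbf 1_{Y>4m}\Big)\le1+\theta m^{-\gamma}(-c+C\theta+C\kappa)\le1 .
\]
Count $\theta/m$ for each floor edge and each edge waiting to be followed, and $\theta\kappa$ for each knot. Under fresh sampling, the exponential of the total is a supermartingale. So each old floor edge contributes a factor of at most $e^{\theta/m}$ to the conditional expectation. Each old vertex-knot contributes at most $1+Cm'/m$.

Now consider an old island-knot. Explore an unconditioned slot, leaving its exit edges waiting, and let $\Xi$ be the final total. Then $\E e^\Xi\le e^{\theta/m}$. Off $E_k$ we have $\Xi=\theta N/m$. Also $\E[N;E_k]\le C(m')^{1-a}$. Therefore
\[
\E[e^\Xi-1;E_k]\le e^{\theta/m}-1-\frac\theta m\,\E[N;E_k^c]\le\frac{C(m')^{1-a}}m .
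\]
Dividing by $\Pb(E_k)\ge c(m')^{-a}$, we see that this knot also contributes at most $1+Cm'/m$. Since $m'/m=R^{-\beta}$, multiplying the contributions gives the claim.
\end{proof}

\subsection{One stage}

Call a vertex or step of $T$ \emph{new} if it is first recorded at stage $k$. Call a link new if it is adjacent to a new step and to no step recorded earlier. A node is new at no more than one stage.

\begin{lemma}\label{lem:stage}
For large $R$ there are $K$ and $k_1$ with the following property. For $k\ge k_1$ there is an event $\mathrm{Fail}_k\in\F_k$ such that
\[
\Qb(\mathrm{Fail}_k\mid\F_{k-1})\le e^{-\sqrt R}\qquad\text{on }\{X_{k-1}\le\log^2R\}.
\]
Off this event, if $T$ has a label below $-r_k$, there are $\rho_k,A_k,B_k,O_k,u_k$ satisfying (i)--(iii), with $\|\rho_k\|^2\le K$. Moreover $A_k\cup B_k\cup\{u_k\}$ contains no knot, and each node of $\operatorname{supp}\rho_k$ is either new or a vertex-knot of stage $k$.
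\end{lemma}

\begin{proof}
Probabilities are under $\Qb$ given $\F_{k-1}$, and we put $\lambda=\log^2R$. Stage $k$ explores part of the reopened islands, and part of a family of independent trees whose expected number is at most $C\lambda m$. By Lemma~\ref{lem:lyap}, the expected number of knots is at most $C\lambda$.

Put $n_1=\eps r^\beta$ and $t=\eps'r$. We choose $\eps$, then $\eps'$, small in terms of $R$, and finally $K$ and $k_1$ large. The failure probabilities in Steps 2 and 3 can be made as small as we wish by these choices.

\textbf{Step 1: barriers at the knots.} At each knot, and from each end, divide the trees numbered $m+1,\dots,2m$ into $cR$ blocks for depth $2r$. These trees are fresh. A block contains a knot with probability at most $Cr^\beta(rm^{-a}+r^2m^{-\alpha})\le CR^{-a}$. So with probability at least $1/3$ it contains no knot and is a barrier down to the floor.

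To \emph{prune} a block, take $j=k-1,\dots,1$ in turn. If the block starts at a label at least $r_j$, delete the first $2m_j$ and last $2m_j$ remaining edges of first passage from $r_j$ to $r_j-1$, together with their descendants. A \emph{shield} is a block without knots which, after pruning, has at least $r^\beta$ edges on each of its lines down to the floor. At most $CR^{1-\beta}r^\beta$ trees are deleted. By Doob's inequality, a block is therefore a shield with probability at least $1/3$.

We require that, from each end of each knot, we meet a shield and later a barrier without knots. This fails with probability at most $C\lambda e^{-cR}$. Fix these blocks. The \emph{zone} of the knot is the interval of trees from one barrier to the other, inclusive. Its \emph{middle} consists of the trees strictly between the barriers, together with the two sides facing them.

On this event the record determines the dummies. Indeed, go through the former island-knots from the latest to the earliest. Any unrecorded exit edge of one of stage $j$ lies in a middle. Thanks to the shields, at least $2m_j$ recorded exit edges come before it, and as many after it. So the dummies are the trees beyond the first and last $2m_j$ exit edges which have been reached and not yet discarded. Call the rest of the record \emph{kept}. The pruned shields of a kept knot are kept. Between them lies no dummy and no edge recorded at an earlier stage. In particular, all nodes of its barriers are new.

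\textbf{Step 2: collars of the island-knots.} Seen from an island-knot, the rest of the tree is a cyclic forest of falling trees. Its \emph{collar} is the strip of depth $t$ formed by its last $2m$ exit trees, the tree on its entrance edge, and its first $2m$ exit trees. Call the collar \emph{bad} if its crossing modulus exceeds $\sqrt K$, or if it contains a vertex with more than $4m$ children or an $r$-island with more than $4m$ exit edges.

Consider first a strip of $8m+2$ independent falling trees. By \eqref{eq:green} and Theorem~\ref{thm:V}, it is bad with probability at most $Cm(tm^{-a}+t^2m^{-\alpha})+Cmt^{-\beta}/\sqrt K$, which is small. By \eqref{eq:reroot}, the central tree of a collar is biased by its value of $Z_t$. By exchangeability, the biased probability of a bad collar is at most
\[
\eta':=\E\big[Z_t/(4m);\ \text{the strip of $8m+2$ trees is bad}\big].
\]
This is also small, by the uniform integrability in Lemma~\ref{lem:br}(b).

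Thus a slot with lowest label $r-t$ contains on average at most $C\eta'm^{-a}$ island-knots with a bad collar. By \eqref{eq:green}, each of the independent trees contains on average at most $Cr$ such slots. A reopened island contains on average at most $C$ of them before conditioning, and $\Pb(E_k)\ge cm^{-a}$. So the expected number of bad collars is at most $C\lambda\eta'$. We require that there are none. All collars are then fully recorded, and their nodes are new.

\textbf{Step 3: the bottom and the hub.} Put $b=r/2$. The rule in Step 1 selects the kept edges of line $b$ without looking beyond that line. These edges therefore carry independent falling trees. Their expected number is at most $C\lambda m$. The probability that there are fewer than $n_1$ of them, and that one reaches the floor, is at most $C\eps$. We count this as a failure. If none reaches the floor then, given Step 1, $T$ has no label below $-r$ and there is nothing to prove.

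So suppose that there are at least $n_1$ kept edges on line $b$. We require three things.

First, there is no knot between lines $b$ and $b+5t$. By \eqref{eq:green}, this fails with probability at most $C\lambda m(tm^{-a}+trm^{-\alpha})$.

Second, the cyclic strip of depth $t$ formed by all kept edges of line $b+t$ has crossing modulus at most $\sqrt K$. This is likely by Lemma~\ref{lem:br}(b) and Corollary~\ref{cor:cyclic}.

Third, one of the first $n_1$ kept trees of line $b$ contains a vertex $u$ between lines $b$ and $b+t$, with $|\ell(u)+b|\le t$, whose first two blocks of children are barriers for depth $4t$. To see that this is likely, take a group of $Dt^\beta$ trees, with $D$ a large constant. By Lemma~\ref{lem:br}(b), its first $t^2$ generations contain at least $Dt^d/2$ vertices with high probability. Since $d=\alpha\beta$, a breadth-first search of these generations finds a vertex with enough children with probability at least $1/2$. With probability at least $c$, the labels on its ancestral path vary by at most $t/2$ and its two blocks are barriers. There are $n_1/(Dt^\beta)$ independent groups, and this number is large.

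Define the zone and middle of $u$ from these two barriers. Finally, require that there are at most $K^{1/4}$ knots. Let $\mathrm{Fail}_k$ be the union of all the failures listed.

\textbf{Step 4: separation.} From here on, consider only kept knots which are not beyond line $b$. Let $\rho_k$ be the sum of the optimal metrics of the chosen barriers, of the collars, and of the cyclic strip, plus $1$ at $u_k:=u$ and at each vertex-knot. For large $K$ its energy is at most $K$. Its support is as claimed.

Let $O_k$ consist of the nodes on or beyond line $b+2t$, the insides of the island-knots, and the middles of the knots and of $u$. Let $B_k$ be the first step of the second barrier of $u$, together with the descent from the corner preceding it. Then $B_k\subset O_k$.

Let $A_k$ consist of $x$, the descent from its end down to line $b$, the steps of the first $n_1$ edges of that line, and the vertices and steps along the tree path from there to $u$, with $u$ excluded. The zone of each knot lies between two shields, each having at least $r^\beta\ge n_1$ edges on line $b$. So the first $n_1$ kept edges are the first $n_1$ edges of line $b$ in $T$, and $A_k$ meets no zone. This gives (i).

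Suppose that a path of length less than $1$ goes from $A_k$ to $O_k$, and stop it when it first enters $O_k$. It avoids $u$ and the vertex-knots, and it traverses no chosen barrier. By (S), it does not reach a middle. If it ends inside an island-knot, it has crossed the strip of depth $t$ around that knot while avoiding the middle. It has then crossed the collar. If it ends on line $b+2t$, it has come from line $b+t$ through consecutive kept trees. It has then crossed the cyclic strip. Both cases are impossible, which proves (ii).

The first part of (iii) is clear. For the second, a step inside an $r$-island can be recorded only as part of an island revealed at some stage $j\le k$. Such an island has at most $4m_j$ exit edges. So a step as in (iii) is unrecorded, and every unrecorded step lies in $O_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rings}]
Put $\lambda=\log^2R$ and $\eps_0=1/(20d)$. For large $R$, Lemma~\ref{lem:lyap} shows that $\exp(\frac12\sum_{j\le k}X_j+\frac12X_k)$ is a $\Qb$-supermartingale. With the comparison of $\Pb$ and $\Qb$, this gives
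\[
\Pb\Big(\sum_{j\le J}X_j>\eps_0\lambda J\Big)\le Ce^{-\eps_0\lambda J/4}.
\]
Off this event, $\Pb\le2^J\Qb$ on $\F_{J+1}$. Moreover, all but $2\eps_0J$ indices satisfy $X_{k-1},X_k\le\lambda$. Consider only these indices.

By Lemma~\ref{lem:stage}, the $\Qb$-probability that more than $\eps_0J$ of them fail or are below $k_1$ is at most $2^Je^{-\sqrt R(\eps_0J-k_1)}$.

A vertex-knot of stage $k$ is still a knot at stage $k+1$ with conditional probability at most $CR^{-d}$. So two of them persist with conditional probability at most $C\lambda^2R^{-2d}$. The $\Qb$-probability that this happens for more than $(1-5\eps_0)J$ indices is at most
\[
2^J\big(C\lambda^2R^{-2d}\big)^{(1-5\eps_0)J}.
\]

Since $2d(1-5\eps_0)=2d-\frac12$, the total $\Pb$-probability of these exceptions is at most $C(R)R^{-(2d-1)J}$ for large $R$. Otherwise, at least $2\eps_0J$ indices have no failure and at most one persisting vertex-knot, which we call $o_k$. Every other node in the support of $\rho_k$ is either new at stage $k$, or is a knot for the last time at stage $k$. This gives (iv).
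\end{proof}

\section{Circle packing}\label{sec:pack}

Let $T$ be as in Section~\ref{sec:every}, and let $\XX^+$ be the barycentric subdivision of $\HH$. It is obtained from $\XX$ by inserting a node in each edge of $\HH$, joined to the two adjacent faces. As $\HH$ is Hamiltonian and has no loops, $\XX^+$ is a simple triangulation of the sphere.

Extend a metric on $\XX$ by giving each inserted node the sum of the values at its two steps. This preserves lower bounds on lengths, and multiplies energy by at most a constant. Connected sets are extended by adding the inserted nodes between their steps.

By the circle packing theorem, $\XX^+$ is the tangency graph of discs $D_v$ with disjoint interiors. We take $D_\omega$ to be the exterior of the unit circle. For the other discs, write $z_v$ for the centre and $r_v$ for the radius. We identify sets of nodes with unions of discs. We use three facts.
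\begin{itemize}
\item The discs met by a Euclidean arc form a connected set in $\XX^+$, since each interstice is bounded by three mutually tangent discs.
\item By the ring lemma \cite{RS}, a step and an adjacent inserted node have comparable radii, provided that neither is adjacent to $\omega$. This is because both have bounded degree.
\item By Bojarski's lemma \cite{Boj}, disjoint discs $D_i$ and their concentric dilates by a factor $\lambda\ge1$ satisfy
\begin{equation}\label{eq:boj}
\Big\|\sum_i\mathbf 1_{\lambda D_i}\Big\|_p\le C\lambda^2p\,\Big\|\sum_i\mathbf 1_{D_i}\Big\|_p,\qquad p\ge2 .
\end{equation}
This is the dual form of the Hardy--Littlewood maximal inequality in $L^{p/(p-1)}$.
\end{itemize}

\begin{lemma}\label{lem:pore}
There is a constant $\Lambda$ with the following property. Let $k$ be successful for the step $x$, and let $\sigma>0$. Suppose that $O_k$ contains a connected set $Q$ of steps and links with $\dist(z_x,Q)\le\sigma$ and $\diam Q\ge2\Lambda\sigma$. Then there is a node $v\ne o_k$ of $\XX^+$ with
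\[
\rho_k(v)>0,\qquad D_x\subset C\Lambda D_v,\qquad\dist(z_x,D_v)\le C\Lambda\sigma .
\]
\end{lemma}

\begin{proof}
We start with an observation. Suppose that $A_k$, and a connected subset of $O_k\setminus\{o_k\}$, both cross the annulus of radii $s$ and $\Lambda s$ around a point $z$. Then some disc $D_v$ with $v\ne o_k$ and $\rho_k(v)>0$ meets $B(z,\Lambda s)$ and has radius at least $s$.

Suppose not. For almost every $y\in[4s,\Lambda s]$, the circle of radius $y$ with $D_{o_k}$ removed is connected and meets both sets. So the discs it meets have total weight at least $1$. Integrating against $dy/y$ and using Cauchy--Schwarz,
\[
\log(\Lambda/4)\le C\sum_{v\ne o_k}\rho_k(v)\frac{r_v}{|z_v-z|}\le C\sqrt{K\log\Lambda},
\]
where the sum is over the discs meeting these circles. This is false for large $\Lambda$.

Now let $s_0=\diam A_k$. If $s_0\ge2\Lambda\sigma$, apply the observation to $Q$, with $z=z_x$ and $s=\sigma$, and note that $r_x\le\sigma$.

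If $s_0<2\Lambda\sigma$, put $s=s_0/(10\Lambda)$. When $r_{u_k}\ge s$, take $v=u_k$. When $r_{u_k}<s$, apply the observation to $B_k$, with $z=z_{u_k}$. Both sets cross the annulus, because they touch $D_{u_k}$, $A_k$ has diameter $s_0$, and $B_k$ is unbounded. In both cases $r_v\ge s$, $\dist(z_x,D_v)\le2s_0$ and $r_x\le s_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Vstar}]
Call the depth $L$. For a small $\theta>0$, put $n=L^{\beta+\theta}$, $t=L^{1-\theta}$ and $j_0=Cn^{1/\beta}$. By Lemma~\ref{lem:br}(c), line $j_0$ of $T$ has between $n$ and $Cn$ edges with probability at least $c/n$. Condition on this event. These edges carry independent falling trees. It therefore suffices to bound the modulus $V^*$ of the paths of steps from line $j_0$ to line $j_0+L$. Write $\Sigma_i$ for line $j_0+it$, where $0\le i\le L^\theta$.

\textbf{Step 1: a likely event.} With conditional probability at least $1-CL^{-\theta/\beta}$, the following hold.
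\begin{enumerate}[(a)]
\item Each line from $j_0$ to $j_0+L$ has between $n/2$ and $Cn$ edges.
\item There is a metric $\rho$ of energy at most $L^{C\theta}$ giving length at least $1$ to every path between two distinct lines $\Sigma_i$.
\item Every step $x$ with $\ell(x)\ge-j_0-L+t$ has at least $c\log L$ successful indices with $r_k\le t/4$, when $T$ is rooted at $x$.
\end{enumerate}
Parts (a) and (b) follow from Lemma~\ref{lem:br}(b) and Corollary~\ref{cor:cyclic}. For (c), recall the standard bound $\Pb(|T|>y)\le Cy^{-1/\alpha}$. By rerooting and Proposition~\ref{prop:rings}, the conditional probability that (a) holds and (c) fails is at most
\[
Cn\big(y^{-1/\alpha}+y\,t^{-(2d-1)}\big).
\]
For $y=L^{d+1/2}$ this equals $C(L^{\theta-1/(2\alpha)}+L^{2d\theta-1/2})$, which is small enough.

Work on this event. The lines $\Sigma_i$ are disjoint closed chains of discs, each surrounding the previous one.

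\textbf{Step 2: well separated lines.} Suppose that $\dist(\Sigma_i,\Sigma_{i+8})>2\diam\Sigma_i$ for every $i$. Then each such pair is separated by a round annulus of radii $D=\diam\Sigma_i$ and $2D$. The metric $2\min(1,r_v/D)$, on the discs meeting this annulus, is admissible for the crossings and has bounded energy. Averaging over $L^\theta/9$ disjoint bands gives $V^*\le CL^{-\theta}$.

Otherwise, fix $i$ with $\dist(\Sigma_i,\Sigma_{i+8})\le2D$, where $D=\diam\Sigma_i$. Put
\[
E=\Sigma_i,\qquad F=\Sigma_{i+6},\qquad\sigma(z)=D\wedge\big(\dist(z,E)+\dist(z,F)\big),\qquad\Omega=\{z:\dist(z,E)\le D\}.
\]
The function $\sigma$ is positive and $2$-Lipschitz.

\textbf{Step 3: covering $\Omega$ by few balls.} Let $\sigma(z)<D/100$. Each circle around $z$ with radius in $[\sigma(z),2\sigma(z)]$ meets all seven lines $\Sigma_i,\dots,\Sigma_{i+6}$. At most two discs of radius larger than $20\sigma(z)$ meet $B(z,2\sigma(z))$. Removing them leaves at most two arcs of the circle, and leaves at least five of the lines intact. Two of these lines meet the same arc. So the remaining discs met by the circle have total $\rho$-weight at least $1$.

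Let $g=\sum_v\rho(v)r_v^{-1}\mathbf 1_{D_v}$. Integrating over the radius shows that the Hardy--Littlewood maximal function of $g$ is at least $c/\sigma(z)$ at $z$. By the maximal inequality in $L^2$,
\[
\int_{\dist(z,E)\le2D}\sigma(z)^{-2}\,dz\le C(1+\|\rho\|^2)\le CL^{C\theta}.
\]
By the Vitali covering lemma, $\Omega$ is therefore covered by $CL^{C\theta}$ balls $B(z,\sigma(z)/10)$ with $z\in\Omega$.

\textbf{Step 4: the steps have small area in each ball.} Fix such a ball, and write $\sigma=\sigma(z)$. Let $x$ be a step on or between $E$ and $F$ whose centre is in the ball, and let $k$ be successful for $x$. We check that Lemma~\ref{lem:pore} applies at a scale comparable to $\sigma$.

If $\sigma(z_x)\ge D/(2\Lambda)$, let $Q$ be $\Sigma_{i+8}$ together with a descent from it. This set lies in $O_k$, is unbounded, and is within distance $4D$ of $z_x$.

If $\sigma(z_x)<D/(2\Lambda)$, both $E$ and $F$ are close enough and large enough, and one of them lies in $O_k$ by (iii). Indeed, $F\subset O_k$ if $\ell(x)$ exceeds the labels of $F$ by at least $t$. Otherwise, for each $j\le k$, the line $E$ lies inside an $(\ell(x)+r_j)$-island whose shore is one of the lines in (a). That island has at least $n/2\ge5Rr_k^\beta$ boundary edges, so $E\subset O_k$.

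By (iv), a node of $\XX^+$ is produced by Lemma~\ref{lem:pore} for at most two indices $k$. So there are $c\log L$ distinct discs $D_v$ within distance $C\sigma$ of $z$ such that $D_x\subset CD_v$. Only boundedly many discs within that distance have radius above $\sigma$. Apply \eqref{eq:boj} to all the others, with $p=c'\log L$ and $c'$ small. Markov's inequality gives
\[
\sum_xr_x^2\le\Big(\frac{Cp}{c\log L}\Big)^p\,C\sigma^2\le CL^{-c_0}\sigma^2,
\]
where the sum is over the steps just considered, and $c_0>0$ does not depend on $\theta$.

\textbf{Step 5: conclusion.} Give weight $Cr_x/\sigma(z_x)$ to each step on or between $E$ and $F$ with centre in $\Omega$. A path of steps from $x_0\in E$ to $F$ must travel Euclidean distance at least $\sigma(z_{x_0})$. Within a quarter of this distance from $z_{x_0}$, the function $\sigma$ is comparable to $\sigma(z_{x_0})$. By the ring lemma, the metric is therefore admissible.

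By Steps 3 and 4, its energy is at most $CL^{C\theta-c_0}$. For small $\theta$ this is at most $CL^{-\theta}$. Since $V^*(n,L)$ is increasing in $n$, the theorem follows with $\eta=\theta/(2\beta)$.
\end{proof}

\section{Transience}\label{sec:trans}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the descent from the root corner of $T_\infty$. Denote its links by $L_0,L_1,\dots$ and its steps by $s_0,s_1,\dots$. Let $e_j$ be the edge of type (iii) at $s_j$. It separates the faces $L_j$ and $L_{j+1}$ of $\HH$, and its other end precedes the root corner in contour order.

\textbf{Step 1: boxes along the descent.} Let $\eta$ be as in Theorem~\ref{thm:Vstar}. Since $\beta>2$, we can choose $\theta,\theta'>0$, small compared with $\eta$, such that
\[
\theta'<\theta<(\beta-1)\theta' .
\]
For $J$ a power of $2$, put $t=J^{1-\theta'}$ and $n=t^\beta J^\theta$. For each multiple $j$ of $t$ in $[J/2,2J]$, the \emph{box} at $j$ is the strip of depth $3t$ formed by the first $n$ trees of line $j$. There are $O(J^{\theta'})$ such boxes.

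The tree $T_\infty$ cut at line $j$ is a labelled BGW tree biased by the number of edges of that line, and the spine passes through a uniformly chosen one. By Lemma~\ref{lem:br}(a), this edge is among the first $n$ with probability at most $Cnj^{-\beta}\le CJ^{\theta-\beta\theta'}$. Otherwise the box is a strip of $n$ independent falling trees, whose left side is part of the descent.

Except with probability $e^{-cJ^\theta}$, the box contains $cJ^\theta$ barriers. Its traversal modulus is then at most $CJ^{-\theta}$, by Proposition~\ref{prop:bounded}. Except with probability $CJ^\theta t^{-\eta}$, its line $2t$ has at most $t^{\beta+\eta}$ edges, and the paths of steps crossing its top third or its bottom third have modulus at most $2t^{-\eta}$, by Theorem~\ref{thm:Vstar}.

By the choice of $\theta$ and $\theta'$, summing over the boxes at scale $J$ gives a total failure probability and a total modulus which are both $O(J^{-c})$. By the Borel--Cantelli lemma, almost surely, for all large $r$ there is a metric $\rho$ on steps, of energy at most $Cr^{-c}$, with the following property. Each $s_i$ with $i\ge r$ lies in the middle third of a box, and every path of steps in that box from $s_i$ to its top, bottom or right side has length at least $1$.

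\textbf{Step 2: every cut is long.} Let $Y$ be a finite set of faces of $\HH$ containing $L_0,\dots,L_r$. Its edge boundary is a finite subgraph of $\HH$ with even degrees. It contains an odd number of the edges $e_i$, all with $i\ge r$. So it contains a cycle $\gamma$ with the same property.

Suppose that $\rho(\gamma)<1$. Given $e_i\in\gamma$, follow $\gamma$ from $s_i$, away from $e_i$. It cannot reach the top, bottom or right side of the box. It must therefore leave the box through another edge $e_{i'}$, which it reaches at the end $s_{i'}$. This pairs off the edges $e_i$ of $\gamma$, contradicting their odd number. Hence $\rho(\gamma)\ge1$.

Give the edge $ss'$ of $\HH$ capacity $\rho(s)+\rho(s')$. By the max-flow min-cut theorem for infinite graphs \cite[Section 3.1]{LP}, there is a unit flow in the dual of $\HH$, from $\{L_0,\dots,L_r\}$ to infinity, which respects these capacities. Its energy is at most $Cr^{-c}$.

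\textbf{Step 3: return to the quadrangulation.} Map each vertex of $T_\infty$ to itself, and each link to the vertex at the common successor of its corners. The edges dual to the three types are mapped as follows.
\begin{enumerate}[(i)]
\item An edge of the first type corresponds to a corner. Send it to the edge of $Q_\infty$ issued from that corner.
\item An edge of the second type is an edge of the tree. If its labels differ, send it to the edge of $Q_\infty$ issued from the corner which starts its downward step. If they agree, send it to the two edges issued from the ends of one of its steps; these corners have the same successor.
\item Send an edge of the third type to the edge of $Q_\infty$ issued from the corner which ends its downward step.
\end{enumerate}
In each case the image is a path of length at most two joining the images of the endpoints. Each edge of $Q_\infty$ is used a bounded number of times, and the map on vertices is finite-to-one. Finally, $L_0,\dots,L_r$ are sent into $B_{r+1}$.

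The image of the flow is thus a unit flow from $B_{r+1}$ to infinity in $Q_\infty$, of energy at most $Cr^{-c}$. Thomson's principle gives the resistance bound, and transience follows.
\end{proof}

\section*{Table of notation}

\begin{tabular}{p{3.2cm}p{11.5cm}}
$\beta,\ a,\ d$ & $2/(\alpha-1)$, $(\alpha+1)/2$, $2\alpha/(\alpha-1)$\\
$\HH,\ \XX,\ \XX^+$ & graph of steps; the same with vertices and links; its subdivision\\
$N,\ z,\ \bar z$ & number of exit edges of a slot; its law; $z(k)\wedge k^{-1-a}$\\
$Z_j$ & number of edges of line $j$\\
$V,\ V^\circ,\ V^*$ & crossing modulus for all paths, paths avoiding holes, paths of steps\\
$v(t),\ w(t)$ & normalised mean crossing modulus; modulus bound for barriers\\
$r_k,\ m_k,\ X_k$ & label scale, width scale and size of stage $k$ of the exploration\\
$D_v,\ z_v,\ r_v$ & disc, centre and radius of the node $v$ in the circle packing
\end{tabular}

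\end{document}
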